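\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cT}{\mathcal T}

\title{Coarse graining for the Fortuin--Kasteleyn measure in random media\\ up to the critical point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the coarse graining of the FK measure in random media holds if and only if the inverse temperature is strictly above the percolation threshold. The result covers every dimension $d\ge2$, every real $q\ge1$ and every law of bounded, independent and identically distributed ferromagnetic couplings. It removes the assumption of slab percolation from a theorem of Wouts. For constant couplings it shows that the slab threshold of the random-cluster and Potts models equals their critical point.

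\medskip\noindent
\emph{Keywords:} Coarse graining, slab percolation, random media, Fortuin--Kasteleyn measure, dilute Ising model. \emph{MSC:} 60K35, 82B44, 82B28.
\end{abstract}

\section{Introduction}

The existence of an infinite cluster says little about what a ferromagnet looks like in a large finite box. For the study of phase coexistence or of the dynamics one needs to know that, whatever the boundary condition, the box contains one crossing FK cluster and no other large cluster. Such a \emph{coarse graining} was built by Pisztora~\cite{Pi} for constant couplings and by Wouts~\cite{W1} for random couplings. The latter underlies the Wulff construction~\cite{W2} and the results on slow dynamics~\cite{W3} and metastability~\cite{BGW} for the dilute Ising model.

Both constructions assume \emph{percolation in slabs}, and it was conjectured that this holds in the whole supercritical phase. For constant couplings and $d\ge3$, the conjecture was proved by Grimmett and Marstrand~\cite{GM} for $q=1$ and by Bodineau~\cite{Bo} for $q=2$. The planar case follows from the work of Beffara and Duminil-Copin~\cite{BD}. The result for $q=1$ has since been extended to other graphs by Contreras, Martineau and Tassion~\cite{CMT} and by Diskin, Easo, Radhakrishnan, Sudakov and Tassion~\cite{DERST}, with proofs that use the independence of the edges. The result for $q=2$ was reproved by Severo~\cite{Se} and extended to real-valued spins by Gunaratnam, Krachun, Panagiotis, Panis and Severo~\cite{GKPPS}. These proofs obtain a positive surface tension from an inequality of Lebowitz, which is not available for Potts models. To our knowledge the conjecture has remained open for general $q$ with constant couplings, and for every $q>1$ with a general law of the couplings, the dilute Ising model included.

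In this article we prove the conjecture for all $d\ge2$, all $q\ge1$ and all the media considered in~\cite{W1}. We also check that the coarse graining fails at the critical point, so that its range of validity is determined exactly.

We end with some comments on the method. When $q>1$, an explored cluster imposes a free boundary condition on the rest of the lattice, and in random media it also biases the couplings far away. We never need a lower bound on connections in this unfavorable environment. We use only that a fresh sample, restricted to the same region, is at least as well connected. If disconnections are not very rare, the unexplored regions provide a family of random domains in each of which a fresh sample makes long connections, and averaging over the domain shows that these connections are hard to cut. This argument, in Section~\ref{s:long}, is the new part of the proof. The other tools are adapted from earlier work, which is cited where they are introduced. In particular, combining influence and Hamming distance inequalities with the sprinkling of Benjamini and Tassion~\cite{BT} is an idea of~\cite{CMT}.

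\section{The model and our results}

\subsection{The random media FK model}

Fix $d\ge2$, a real $q\ge1$, and a probability measure $\rho$ on $[0,1]$ with mean $\bar J>0$. The couplings $J_e$ are independent with law $\rho$; their law is $\mathbb P$ and their expectation $\E$. We identify a configuration $\omega$ with its set of open edges. On a finite graph, the \emph{quenched} measure at inverse temperature $\beta>0$ is
\[
 \Phi^J_\beta(\omega)=\frac1{Z}\,q^{k(\omega)}\prod_{e\in\omega}y_e,\qquad y_e=e^{\beta J_e}-1,
\]
where $k(\omega)$ is the number of clusters. The \emph{averaged} measure is $\E\Phi^J_\beta$. The edge parameters $p(J_e)$ of~\cite{W1} reduce to this form: take $\beta=-\log(1-p(1))$ and replace $J_e$ by $-\beta^{-1}\log(1-p(J_e))$.

A boundary condition is an identification of boundary vertices. As in~\cite{W1}, $\Phi^{J,\pi}_\Lambda$ is the measure on the edges touching $\Lambda\subset\Z^d$ with boundary condition $\pi$, the letters $f$ and $w$ stand for free and wired, and $\partial\Lambda$ is the exterior vertex boundary. We put
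\[
 B_n(x)=\{y:\|y-x\|_\infty\le n\},\qquad \Sigma_n(x)=\{y:\|y-x\|_\infty=n\},
\]
and omit $x$ when $x=0$. An edge is \emph{inside} a set if both its endpoints belong to it. The translation by $z$ is $\tau_z$.

Let $\mu^f_{n,\beta}$ be the averaged measure on the edges inside $B_n$, and let $\mu^w_{n,\beta}$ be the one with $\Sigma_n$ identified to a point. Define
\[
 \mu_\beta=\lim_n\mu^w_{n,\beta},\qquad\theta(\beta)=\mu_\beta(0\lr\infty),\qquad\beta_c=\inf\{\beta:\theta(\beta)>0\}.
\]
The measure $\mu_\beta$ is invariant under the isometries of $\Z^d$.

The quenched measures satisfy the DLR equation and the FKG inequality, and they increase with $J$, $\beta$ and the boundary condition~\cite{Gr}. Together with Harris' inequality for $\mathbb P$, this shows that the averaged measures satisfy the FKG inequality and increase with $\beta$ and the boundary condition. Moreover, on disjoint edge sets an averaged measure dominates the product of the free averaged measures~\cite[Proposition 3.2]{W1}. It does not satisfy the DLR equation.

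\subsection{Slab percolation}

Let $S_{n,H}=\{1,\dots,n-1\}^{d-1}\times\{1,\dots,H-1\}$. For $d\ge3$, the assumption (\textbf{SP}) of~\cite{W1} is that for some $H$,
\[
 \inf_n\ \inf_{x,y\in S_{n,H}\cup\partial S_{n,H}}\E\Phi^{J,f}_{S_{n,H}}(x\lr y)>0 .
\]
For $d=2$ it is that for some sequence $H(n)=o(n)$,
\[
 \lim_n\E\Phi^{J,f}_{S_{n,H(n)}}(\text{the two vertical faces of }\partial S_{n,H(n)}\text{ are connected})>0 .
\]
Let $\Lambda_N=\{1,\dots,N-1\}^d$. We call (\textbf{CG}) the following property: there are $c>0$ and $C<\infty$ such that, for all large $N$ and all $l\in[C\log N,N]$,
\[
 \E\inf_\pi\Phi^{J,\pi}_{\Lambda_N}\left(\begin{array}{l}\text{some cluster touches every face of }\partial\Lambda_N,\\ \text{and no other cluster has diameter}\ge l\end{array}\right)\ge1-e^{-cl}.
\]
The main theorem of~\cite{W1}, Theorem 2.1 there, states that (\textbf{SP}) implies (\textbf{CG}).

\subsection{Our results}

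\begin{theorem}\label{t:main}
For every $d\ge2$, $q\ge1$, $\rho$ and $\beta>0$,
\[
 \beta>\beta_c\quad\Longleftrightarrow\quad\textup{(\textbf{SP})}\quad\Longleftrightarrow\quad\textup{(\textbf{CG})}.
\]
\end{theorem}

The choice $\rho=\delta_1$ gives the statement for constant couplings.

\begin{corollary}
For every $d\ge3$ and $q\ge1$, the slab percolation threshold of the random-cluster model on $\Z^d$ equals its critical point.
\end{corollary}

Consequences for the density of the crossing cluster and for the dilute Ising model are given in Section~\ref{s:appl}.

\subsection{Overview of the paper}

Section~\ref{s:tools} contains general estimates on the averaged measure, most of which cost an arbitrarily small increase of $\beta$. In Section~\ref{s:local} we show that the infinite clusters meeting a box are connected within a polynomially larger box. The core of the paper is Section~\ref{s:long}: for any $K$ and along a sequence of scales $m$, the probability that $B_m$ is not connected to distance $m^K$ is smaller than any negative power of $m$. Section~\ref{s:unique} deduces the uniqueness of large clusters after sprinkling, and Section~\ref{s:renorm} concludes by renormalization.

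The constants $c,C$ may change from line to line. They depend on $d,q,\rho$ and on the inverse temperatures involved, and never on the scales.

\section{Estimates on the averaged measure}\label{s:tools}

In this section $0<\beta<\beta'$ are fixed. Lemmas~\ref{l:sprinkle} and~\ref{l:conc} are proved for the averaged measure on an arbitrary finite graph, with constants that do not depend on the graph, so they also hold in infinite volume. In these two lemmas $\mu_\beta$ stands for any of these measures.

\subsection{Sprinkling}

On a finite graph, let $\Phi^J_{e,1}$ and $\Phi^J_{e,0}$ be the quenched measures with $e$ forced to be open and closed. They do not depend on $J_e$, and
\begin{equation}\label{e:mix}
 \Phi^J=w_e\Phi^J_{e,1}+(1-w_e)\Phi^J_{e,0},\qquad w_e=\frac{y_e}{y_e+Q_e},
\end{equation}
where $Q_e\in[1,q]$ does not depend on $J_e$. In particular $w_e\ge(1-e^{-\beta J_e})/q$ and $1-w_e\ge e^{-\beta}$. For an increasing function $f$, put
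\[
 I_e(f)=\E\big[\Phi^J_{e,1}(f)-\Phi^J_{e,0}(f)\big]\ge0 .
\]
If $\beta$ varies on the edge $e$ alone, the derivative of $w_e$ is $Q_eJ_ee^{\beta J_e}/(y_e+Q_e)^2\ge J_ee^{-\beta}/q$. Hence
\begin{equation}\label{e:russo}
 \frac{d}{d\beta}\,\E\Phi^J_\beta(f)\ge\frac{\bar Je^{-\beta}}{q}\sum_eI_e(f).
\end{equation}

An \emph{$\eps$-sprinkling} is a Bernoulli configuration $\gamma$ of parameter $\eps$, independent of everything else. It may open edges with $J_e=0$. The next lemma compares derivatives in the manner of~\cite{AG}.

\begin{lemma}\label{l:sprinkle}
For $\eps>0$ small enough the following holds.
\begin{enumerate}
\item[(i)] Let $\gamma$ be an $\eps$-sprinkling. If $\omega\sim\mu_\beta$, then $\omega\cup\gamma$ is dominated by $\mu_{\beta'}$. If $\omega\sim\mu_{\beta'}$, then $\omega\setminus\gamma$ dominates $\mu_\beta$.
\item[(ii)] The averaged measure at $\beta$ with media law $\rho^+=(1-\eps)\rho+\eps\delta_1$ is dominated by $\mu_{\beta'}$. The one at $\beta'$ with media law $\rho^-=(1-\eps)\rho+\eps\delta_0$ dominates $\mu_\beta$.
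\end{enumerate}
\end{lemma}

\begin{proof}
Let $f$ be increasing. Let $g(b,u)$ be its expectation at inverse temperature $b\le\beta'$, under one of the four perturbations with $u\le1/2$ in place of $\eps$.

In case (i), $g(b,u)=\mu_b(f_u)$, where the increasing function $f_u$ is the average over $\gamma$ of $f(\omega\cup\gamma)$ or of $f(\omega\setminus\gamma)$. Russo's formula and monotonicity give
\[
 |\partial_ug|\le2\sum_e\mu_b\big(f_u(\omega\cup\{e\})-f_u(\omega\setminus\{e\})\big)\le2\sum_eI_e(f_u).
\]
In case (ii), \eqref{e:mix} gives $|\partial_ug|\le\sum_eI_e(f)$, computed with the perturbed media law, whose mean is at least $\bar J/2$. In all cases \eqref{e:russo} yields $|\partial_ug|\le C\partial_bg$. Integration along a segment of the $(b,u)$-plane proves the claim for $\eps\le\min(1/2,(\beta'-\beta)/C)$.
\end{proof}

\subsection{Concentration}

Call a function $X(\omega)$ \emph{regular} if it is increasing, depends on finitely many edges, and changes by at most $1$ when one edge is modified. The next lemma plays, in random media, the role of the Hamming distance inequality of Grimmett and Piza~\cite{GP}.

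\begin{lemma}\label{l:conc}
There is $c>0$ such that, for every regular $X$ and $t\ge0$,
\[
 \mu_{\beta'}\big(X\le\mu_\beta(X)-t\big)\le e^{-ct}\qquad\text{and}\qquad\mu_\beta\big(X\ge\mu_{\beta'}(X)+t\big)\le e^{-ct}.
\]
\end{lemma}

\begin{proof}
Let $\beta''=\sqrt{\beta\beta'}$ and $\lambda=\log(\beta'/\beta'')$. Passing from $\beta''$ to $\beta'$ multiplies each nonzero $y_e$ by at least $e^\lambda$. A tilt by $e^{-uX}$, with $0\le u\le\lambda$, divides the conditional odds of an edge by at most $e^\lambda$. By Holley's criterion, $\Phi^J_{\beta'}$ tilted in this way dominates $\Phi^J_{\beta''}$. Integrating over $u$, we get
\[
 Y(J):=-\log\Phi^J_{\beta'}(e^{-\lambda X})\ge\lambda\Phi^J_{\beta''}(X).
\]
The function $Y$ is increasing. The restrictions of $\Phi^J_{e,1}$ and $\Phi^J_{e,0}$ to the other edges have a density ratio in $[1/q,q]$. So by \eqref{e:mix}, a change of one coupling changes $Y$ by at most $\lambda+\log q$.

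Take $\eps$ from Lemma~\ref{l:sprinkle} for the pair $(\beta,\beta'')$, and $u_0\in(0,1]$ with $e^{-u_0(\lambda+\log q)}\ge1-\eps$. For $0\le u\le u_0$, tilt $\mathbb P$ by $e^{-uY}$. The conditional law of each coupling given the preceding ones then has density at least $1-\eps$ with respect to $\rho$. So the tilted measure dominates the product of the $\rho^-$, and by Lemma~\ref{l:sprinkle}(ii) it gives $Y$ a mean of at least $\lambda\mu_\beta(X)$. Jensen's inequality and integration over $u$ give
\[
 \mu_{\beta'}(e^{-u_0\lambda X})\le\E e^{-u_0Y}\le e^{-u_0\lambda\mu_\beta(X)} .
\]
The first claim follows from Markov's inequality.

For the second, take $Y=\log\Phi^J_\beta(e^{\lambda X})\le\lambda\Phi^J_{\beta''}(X)$, tilt $\mathbb P$ by $e^{uY}$, and compare with $\rho^+$ for the pair $(\beta'',\beta')$. The same steps give $\mu_\beta(e^{u_0\lambda X})\le e^{u_0\lambda\mu_{\beta'}(X)}$.
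\end{proof}

For an increasing local event $\cA$ other than the sure event, let $X_\cA(\omega)$ be the least number of edges that must be closed to leave $\cA$. This function is regular, and therefore
\begin{equation}\label{e:hamming}
 \mu_{\beta'}(\cA^c)\le\exp\big(-c\,\mu_\beta(X_\cA)\big).
\end{equation}

\subsection{Influence of the boundary condition}

From now on $\mu_\beta$ is the infinite volume measure. The first part of the next lemma quantifies the classical free energy argument for uniqueness; see~\cite[Chapter 4]{Gr}.

\begin{lemma}\label{l:bc}
Let $\cA$ be an increasing event depending on the edges inside $B_n$.
\begin{enumerate}
\item[(i)] For $R\ge4n$, we have $\mu_\beta(\cA)\le\mu^f_{R,\beta'}(\cA)+Cn^d/R$.
\item[(ii)] If $n$ and $k$ are large enough and $\mu_\beta(\cA^c)\le e^{-k}$, then $\mu^f_{n^{d+1},\beta'}(\cA^c)\le e^{-ck}$.
\end{enumerate}
\end{lemma}

\begin{proof}
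(i) Let $r=\lfloor R/4\rfloor$. The wired and free partition functions of $B_r$ satisfy $|\log Z^w-\log Z^f|\le|\Sigma_r|\log q$. The derivative of $\log Z$ at inverse temperature $b$ is $\sum_{e:J_e>0}J_e(1-e^{-bJ_e})^{-1}\Phi^J_b(\omega_e)$, and the coefficients are at least $1/b$. Consequently
\[
 \int_\beta^{\beta'}\sum_e\big(\mu^w_{r,b}(\omega_e)-\mu^f_{r,b}(\omega_e)\big)\,db\le Cr^{d-1}.
\]
For some $b\in[\beta,\beta']$ and some $e$, the summand is at most $C/r$. An isometry sending $e$ to a given edge $e'$ inside $B_n$ sends $B_r$ into $B_{R-1}$. By monotonicity, $\mu^w_{R,b}(\omega_{e'})-\mu^f_{R,b}(\omega_{e'})\le C/r$. A monotone coupling of these two measures thus has a disagreement inside $B_n$ with probability at most $Cn^d/R$. We conclude with $\mu_\beta(\cA)\le\mu^w_{R,b}(\cA)$ and $\mu^f_{R,b}(\cA)\le\mu^f_{R,\beta'}(\cA)$.

(ii) Take $\beta<\beta_1<\beta_2<\beta'$. Lemma~\ref{l:sprinkle}(i) gives $\eps^l\mu_{\beta_1}(X_\cA\le l)\le e^{-k}$. For $l=k/(2\log(1/\eps))$ we get $\mu_{\beta_1}(X_\cA>l)\ge3/4$, and then $\mu^f_{n^{d+1},\beta_2}(X_\cA>l)\ge1/2$ by (i). Now apply \eqref{e:hamming} in this free box.
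\end{proof}

\subsection{A sharp threshold}

For an event $\cA$, let $\cA^{(s)}=\bigcup_{z\in B_s}\tau_z\cA$. The proof below uses the encoding of Graham and Grimmett~\cite{GG}, and spreads influences by translation as in~\cite{DKT}.

\begin{lemma}\label{l:sharp}
There is $\alpha\in(0,1)$ such that, for all large $s$ and every increasing local event $\cA$,
\[
 \mu_\beta(\cA)\ge s^{-\alpha}\quad\Longrightarrow\quad\mu_{\beta'}(\cA^{(s)})\ge1-s^{-\alpha}.
\]
\end{lemma}

\begin{proof}
We use the following form of the influence theorem of~\cite{BKKKL}; see~\cite[Section 4.5]{Gr2}. Consider an increasing subset of $[0,1]^n$ of Lebesgue measure $P$. Let $\mathrm{Inf}_i$ be the probability that its indicator changes when the $i$-th coordinate goes from $0$ to $1$. Then, with an absolute constant $c$,
\[
 \sum_i\mathrm{Inf}_i\ge cP(1-P)\log\frac1{2\max_i\mathrm{Inf}_i}.
\]
On a finite graph, generate each $J_e$ as an increasing function of a uniform variable $V_e$. Then generate the edges in a fixed order: $e$ is open if a uniform variable $U_e$ exceeds the $\Phi^J$-probability that $e$ is closed given the preceding edges. The result has the averaged law and is increasing in $(U,V)$.

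Let $\cB$ be increasing. By \eqref{e:mix}, the influence of $V_e$ on $\cB$ is at most $I_e(\cB)$. Given $J$, the influence of $U_e$ is at most the mean of $\Phi^J_{e,1}(\cB\mid\xi)-\Phi^J_{e,0}(\cB\mid\xi)$, where $\xi$ is the state of the preceding edges under $\Phi^J$. Both terms increase with $\xi$, and $\Phi^J$ lies stochastically between $\Phi^J_{e,0}$ and $\Phi^J_{e,1}$. So the influence of $U_e$ is also at most $I_e(\cB)$. Writing $P=\E\Phi^J(\cB)$, we obtain
\begin{equation}\label{e:kkl}
 \sum_eI_e(\cB)\ge cP(1-P)\log\frac1{2\max_eI_e(\cB)}.
\end{equation}

Now let $\tilde\mu_b$ be the averaged measure on a very large torus, and let $\beta''=(\beta+\beta')/2$. By Lemma~\ref{l:bc}(i), $\tilde\mu_{\beta''}(\cA)\ge s^{-\alpha}/2$. Put $h=\lfloor\sqrt s\rfloor$ and
\[
 \delta_k(b)=\tilde\mu_b\big(\cA^{((k+1)h)}\setminus\cA^{((k-1)h)}\big),\qquad1\le k<h .
\]
Since $\sum_k\delta_k(b)\le2$, there is $k$ such that $\delta_k(b)\le4/(h-1)$ on at least half of $[\beta'',\beta']$. Let $\cB=\cA^{(kh)}$, and take $b$ in that half. For $z\in B_h$ we have $\tilde\mu_b(\cB\triangle\tau_z\cB)\le\delta_k(b)$. By \eqref{e:mix} and the bounds on $w_e$, the measures $\E\Phi^J_{e,1}$ and $\E\Phi^J_{e,0}$ are at most $C\tilde\mu_b$. Translation invariance then gives
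\[
 |I_{e+z}(\cB)-I_e(\cB)|\le C/h\qquad(z\in B_h).
\]
If some $I_e(\cB)$ exceeds $s^{-1/4}$, it follows that $\sum_eI_e(\cB)\ge|B_h|s^{-1/4}/2\ge\log s$. Otherwise we use \eqref{e:kkl}. In both cases, \eqref{e:russo} shows that the logarithm of the odds of $\cB$ has derivative at least $c\log s$ at $b$.

The odds are thus multiplied by at least $s^{c'}$ between $\beta''$ and $\beta'$. If $\alpha\le c'/3$, this gives $\tilde\mu_{\beta'}(\cA^{(s)})\ge1-s^{-\alpha}$. The torus measure is dominated by $\mu^w_{R,\beta'}$ on any box $B_R$ that it contains, and we let $R\to\infty$.
\end{proof}

\subsection{A substitute for the DLR equation}

The following one-sided inequality is all that we need to know about conditioning.

\begin{lemma}\label{l:fresh}
Let $G\subset\Z^d$ be finite. Let $\cB$ be a local event on which every edge with exactly one endpoint in $G$ is closed, and which is preserved when edges inside $G$ are closed. For every increasing function $f$ of the edges inside $G$,
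\[
 \mu_\beta(f\mathbf 1_\cB)\le\mu_\beta(f)\,\mu_\beta(\cB).
\]
\end{lemma}

\begin{proof}
Let $\Phi^J$ be the quenched measure of a large wired box, and $\Phi^J_G$ the free measure on the edges inside $G$. Condition on the edges that are not inside $G$. When the boundary edges of $G$ are closed, the conditional law is $\Phi^J_G$. The FKG inequality gives
\[
 \Phi^J(f\mathbf 1_\cB)\le\Phi^J_G(f)\,\Phi^J(\cB)\le\Phi^J(f)\,\Phi^J(\cB).
\]
Taking $f=\omega_e$ with $e$ inside $G$, we see that $\omega_e$ and $\mathbf 1_\cB$ have a nonpositive covariance. So $\Phi^J(\cB)$ is a nonincreasing function of the couplings inside $G$. On the other hand, $\Phi^J_G(f)$ is an increasing function of these couplings alone. Harris' inequality, applied to these couplings, bounds the mean of the middle term by $\E\Phi^J_G(f)\,\E\Phi^J(\cB)\le\E\Phi^J(f)\,\E\Phi^J(\cB)$. Let the box grow.
\end{proof}

\section{Connections at polynomial scales}\label{s:local}

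\subsection{Passage times}

The \emph{cost} of a path is its number of closed edges.

\begin{lemma}\label{l:fpp}
For $\beta>\beta_c$ there are $c,C>0$ with the following properties.
\begin{enumerate}
\item[(i)] Let $x_1,\dots,x_k\in B_N$. Let $Y$ be the least number of edges inside $B_N$ that must be opened to connect each of these points to $\Sigma_N$. Then $\mu_\beta(Y\ge Ck+t)\le e^{-ct}$ for $t\ge0$.
\item[(ii)] Let $\mathcal F_n(u)$ be the event that any two points of $B_n(u)$ are joined inside $B_{2n}(u)$ by a path of cost at most $C\log n$. Then $\mu_\beta(\mathcal F_n(u))\ge1-n^{-3d}$ for $n\ge2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $\beta_c<\beta_1<\beta_2<\beta$. If $T\ge0$ and $-T$ is regular, Lemma~\ref{l:conc} gives
\begin{equation}\label{e:mean}
 \mu_{\beta_2}(T)\le C\log\frac1{\mu_{\beta_1}(T=0)}\qquad\text{and}\qquad\mu_\beta\big(T\ge\mu_{\beta_2}(T)+t\big)\le e^{-ct}.
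\end{equation}

(i) The least cost from $x_a$ to $\Sigma_N$ vanishes with $\mu_{\beta_1}$-probability at least $\theta(\beta_1)$. Since $Y$ is at most the sum of these costs, $\mu_{\beta_2}(Y)\le Ck$. Apply the second inequality of \eqref{e:mean} to $Y$.

(ii) We use reflections as in~\cite{Ce}. By symmetry, some $z$ with $z_1=r$ is connected to $0$ inside $B_r$ with $\mu_{\beta_1}$-probability at least $\theta(\beta_1)/|B_r|$. By reflection and the FKG inequality, $0$ and $2r\mathbf e_1$ are connected inside $B_r\cup B_r(2r\mathbf e_1)$ with probability at least the square of this. Given $x,y\in B_n$, change the coordinates one at a time, using single edges to correct parities. This shows that $x\lr y$ inside $B_{2n}$ with probability at least $n^{-C}$. Apply \eqref{e:mean} to the least cost from $x$ to $y$ inside $B_{2n}$, with $t$ a large multiple of $\log n$, and sum over $x,y$.
\end{proof}

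\subsection{Merging clusters}

Let $\xi$ be a fixed configuration in a finite box, and let $\Gamma$ be a set of vertices that meets $n$ clusters of $\xi$. A configuration $\xi'\supset\xi$ \emph{splits} a set $Q$ if $Q\cap\Gamma$ meets at least two clusters of $\xi'$. The following is a variant of the sampling lemma of Karger, Klein and Tarjan~\cite{KKT}.

\begin{lemma}\label{l:merge}
Let $Q_a\subset Q'_a$ be finitely many sets, with the $Q'_a$ disjoint. Assume that whenever some $\xi'\supset\xi$ splits $Q_a$, there is a path inside $Q'_a$, of cost at most $l$ for $\xi$, between two points of $\Gamma$ that are not connected in $\xi'$. Let $\gamma$ be an $\eps$-sprinkling. With probability at least $1-e^{-t/4}$, the configuration $\xi\cup\gamma$ splits at most $2(n+t)\eps^{-l}$ of the $Q_a$.
\end{lemma}

\begin{proof}
Start from $\xi'=\xi$ and examine the $Q_a$ in turn. If $\xi'$ splits $Q_a$, choose a path as in the assumption and test whether its $\xi$-closed edges belong to $\gamma$. If they do, add them to $\xi'$. Each test succeeds with conditional probability at least $\eps^l$. Each success lowers the number of clusters meeting $\Gamma$, so there are fewer than $n$ successes. Every $Q_a$ split by $\xi\cup\gamma$ gives rise to a test. By Chernoff's bound, $\lceil2(n+t)\eps^{-l}\rceil$ tests yield fewer than $n$ successes with probability at most $e^{-t/4}$.
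\end{proof}

\subsection{A locally dense cluster}

\begin{lemma}\label{l:giant}
Let $\beta_c<\beta<\beta'$ and $\theta=\theta(\beta)$. There is an integer $\kappa\ge2$ such that, for large $n$, the event
\[
 \mathcal C_n=\{0\text{ is connected inside }B_{n^\kappa}\text{ to at least }\tfrac34\theta|B_n|\text{ points of }B_n\}
\]
satisfies $\mu_{\beta'}(\mathcal C_n)\ge\theta^2/8$.
\end{lemma}

\begin{proof}
Let $\omega\sim\mu_\beta$, let $\gamma$ be the sprinkling of Lemma~\ref{l:sprinkle}, and put $r=\lfloor n^\kappa/2\rfloor$. Restrict $\omega$ to $B_r$, and let $\Gamma$ be the set of points connected to $\Sigma_r$. It meets at most $Cr^{d-1}$ clusters. Apply Lemma~\ref{l:merge}, with $t=r$, to the boxes $B_n(u)\subset B_{2n}(u)$ such that $u\in5n\Z^d\cap B_{r/2}$ and $\mathcal F_n(u)$ holds. Here $\eps^{-l}=n^{C'}$. The expected proportion of $u\in5n\Z^d\cap B_{r/2}$ for which $\omega\cup\gamma$ splits $B_n(u)$ is at most
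\[
 n^{-3d}+e^{-r/4}+Cn^{d+C'}/r ,
\]
which tends to $0$ if $\kappa>d+C'$. Choose the best $u$ and translate it to the origin. With probability $1-o(1)$, all the points of $B_n$ that lie in infinite clusters of $\omega$ are then connected by $\omega\cup\gamma$ inside $B_{2r}$.

The proportion of such points in $B_n$ has mean $\theta$, so it is at least $3\theta/4$ with probability at least $\theta/4$. By the FKG inequality, this happens together with $0\lr\infty$ with probability at least $\theta^2/4$. Lemma~\ref{l:sprinkle}(i) ends the proof.
\end{proof}

\section{Existence of long paths}\label{s:long}

\begin{proposition}\label{p:long}
Let $\beta>\beta_c$ and let $K\ge2$ be an integer. There are arbitrarily large $m$ such that
\begin{equation}\label{e:long}
 \mu_\beta(B_m\nleftrightarrow\Sigma_{m^K})\le\exp(-\log^2m).
\end{equation}
\end{proposition}

Throughout this section we take a large $m$ for which \eqref{e:long} \emph{fails}, and we put $N=m^K$. We prove that \eqref{e:long} then holds with $N^2$ in place of $m$.

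\subsection{Choice of the parameters}

The increasing function $\theta(\cdot)$ has a continuity point in $(\beta_c,\beta)$. We can therefore fix
\[
 \beta_c<\beta_0<\beta_1<\dots<\beta_5<\beta\qquad\text{with}\qquad\theta(\beta_5)\le1.1\,\theta,\quad\theta:=\theta(\beta_0).
\]
Let $\eps$ be valid in Lemma~\ref{l:sprinkle} for all consecutive pairs $(\beta_i,\beta_{i+1})$. Take $\kappa$ from Lemma~\ref{l:giant} for $(\beta_0,\beta_2)$, and $\alpha$ from Lemma~\ref{l:sharp} for $(\beta_2,\beta_3)$. Put
\[
 \eta=\frac{\alpha}{32\kappa},\qquad i_*=\lceil2dK/\eta\rceil .
\]
None of these depends on $m$. The scales are
\[
 s=\lfloor m^{1/(8\kappa)}\rfloor,\qquad\ell=s^{2\kappa}\le m^{1/4},\qquad L=\lceil\log^3m\rceil,\qquad M=\lceil m^{3\eta}\rceil .
\]
Note that $Ms^{-\alpha}\to0$. With $c,C$ the constants of Lemma~\ref{l:fpp}(i) at $\beta_1$, define $\lambda_0=1$ and, for $0\le i<i_*$,
\begin{equation}\label{e:levels}
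 j_i=\Big\lceil C+\frac{2+\log(5/\lambda_i)}{c}\Big\rceil,\qquad\lambda_{i+1}=\frac{\lambda_i\,\eps^{2j_i}}{4L}.
\end{equation}
Finally let $D_i=2(j_i+\dots+j_{i_*-1})$, with $D_{i_*}=0$.

We call a quantity \emph{polylogarithmic} if it is bounded by a fixed power of $\log m$. Since $i_*$ is fixed, induction shows that each $1/\lambda_i$ is polylogarithmic and that $D_0=O(\log\log m)$.

\subsection{Deep disconnections}

Let $T(\cdot,\cdot)$ be the least cost of a path inside $B_N$, and put
\[
 G_i=\{x\in B_N:T(x,\Sigma_N)>D_i\},\qquad\mathcal V=\{B_m\subset G_0\}.
\]
The sets $G_i$ increase with $i$, and the event $\mathcal V$ is decreasing.

\begin{lemma}\label{l:deep}
There is a polylogarithmic $\chi$ such that $\mu_{\beta_1}(\mathcal V)\ge e^{-\chi}$.
\end{lemma}

\begin{proof}
Let $\omega\sim\mu_{\beta_2}$ and $\mathcal D=\{B_m\nleftrightarrow\Sigma_N\}$. Call \emph{cheap} a self-avoiding path inside $B_N$ from $B_m$ to $\Sigma_N$ with cost at most $D_0$. On $\mathcal D$, choose a maximal family of cheap paths whose sets of closed edges are disjoint, and let $\mathcal N$ be its size. A sprinkling opens these paths independently, each with probability at least $\eps^{D_0}$. Since \eqref{e:long} fails,
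\[
 e^{-\log^2m}<\mu_\beta(\mathcal D)\le\mu_{\beta_2}\big(\mathbf 1_{\mathcal D}(1-\eps^{D_0})^{\mathcal N}\big).
\]
So the event $\mathcal D\cap\{\mathcal N\le2\eps^{-D_0}\log^2m\}$ has probability at least $\frac12e^{-\log^2m}$.

On this event, let $F$ be the set of edges within distance $D_0+1$ of a closed edge of the family. Its size is polylogarithmic. By maximality every cheap path contains a closed edge of the family, hence at least $D_0+1$ edges of $F$. Thus $\omega\setminus F\in\mathcal V$. A sprinkling $\gamma$ contains $F$ with probability $\eps^{|F|}$, and $\omega\setminus\gamma$ dominates $\mu_{\beta_1}$.
\end{proof}

\subsection{Robust connections}

A set is \emph{$s$-separated} if its points are at mutual $\|\cdot\|_\infty$-distance larger than $s$. For $U\subset\Z^d$ and $a\in\Z^d$, define the increasing event
\[
 \mathcal R(U,a)=\left\{\begin{array}{l}\text{for every set $F$ of at most $L$ edges with no endpoint in $U$,}\\ \text{$0$ is connected to $a$ by $\omega\setminus F$ inside $B_{2N}$}\end{array}\right\}.
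\]
The next lemma is the key step. It gives no information on the shape of $U$. What matters is that, at resolution $s$, the set $U$ is hardly larger than the set $A$ of available displacements.

\begin{lemma}\label{l:robust}
There are an $s$-separated set $A\subset B_{2N}$ with $|A|\ge m^{d/2}$, a set $U$ covered by $m^{2\eta}|A|$ boxes of radius $s$, and $\delta>0$ with $1/\delta$ polylogarithmic, such that
\[
 \mu_{\beta_2}(\mathcal R(U,a))\ge\delta\qquad\text{for all }a\in A .
\]
\end{lemma}

\begin{proof}
\emph{Step 1: choice of a level.} Let $\nu=\mu_{\beta_1}(\,\cdot\mid\mathcal V)$, and consider the deterministic sets
\[
 W_i=\{x\in B_N:\nu(x\in G_i)\ge\lambda_i\},\qquad0\le i\le i_* .
\]
They increase with $i$ and contain $B_m$. Let $n_i$ be the largest size of an $s$-separated subset of $W_i$. We have $n_0\ge(m/s)^d$ and $n_{i_*}\le|B_N|\le m^{\eta i_*}$. Hence $n_{i+1}\le m^\eta n_i$ for some $i<i_*$. Fix this $i$, write $\lambda=\lambda_i$ and $j=j_i$, and let $W\subset W_i$ be $s$-separated with $|W|=n_i$. Then $W_{i+1}$ is covered by $m^\eta|W|$ boxes of radius $s$.

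Define the polylogarithmic numbers $k=\lceil\chi+\log(4/\lambda)\rceil$ and $t=\lceil4k/\lambda\rceil$. In Steps 2 to 4, $\cT$ is an arbitrary fixed subset of $W$ with $t$ points, listed in some order.

\smallskip
\emph{Step 2: deep points are close to each other.} Let $\mathcal S$ be the event that $\cT\cap G_i$ contains $k$ points $x_1,\dots,x_k$ with $T(x_a,x_b)>2j$ for all $a\ne b$. For such points, consider the edge boundaries of the sets $\{y:T(x_a,y)\le u\}$, where $1\le a\le k$ and $0\le u<j$. These $kj$ boundaries are closed and pairwise disjoint. Each separates $x_a$ from $\Sigma_N$, because $D_i\ge2j$. So the variable $Y$ of Lemma~\ref{l:fpp}(i) is at least $kj$. By \eqref{e:levels} and $t/k\le5/\lambda$,
\[
 \mu_{\beta_1}(\mathcal S)\le\binom tk e^{-c(j-C)k}\le e^{-k}.
\]
Lemma~\ref{l:deep} then gives $\nu(\mathcal S)\le e^{\chi-k}\le\lambda/4$.

For $G\subset B_N$, let $Z(\omega,G)$ be the number of points of $\cT$ that are joined to an earlier point of $\cT$ by a path inside $G$ of cost at most $2j$. A path in $B_N$ of cost at most $2j$ that starts in $G_i$ stays in $G_{i+1}$. So the points of $\cT\cap G_i$ not counted in $Z(\omega,G_{i+1})$ are at mutual $T$-distance larger than $2j$. Outside $\mathcal S$ there are fewer than $k$ of them. Since $\cT\subset W_i$,
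\begin{equation}\label{e:Z}
 \nu\big(Z(\omega,G_{i+1})\big)\ge\lambda t-k-t\nu(\mathcal S)\ge\lambda t/2 .
\end{equation}

\emph{Step 3: the domain is made independent of the configuration.} The equality $G_{i+1}=G$ is equivalent to two conditions. Every point of $B_N\setminus G$ is reached from $\Sigma_N$ by a path of cost at most $D_{i+1}$ that avoids $G$. Every path from $\Sigma_N$, stopped on entering $G$, has cost larger than $D_{i+1}$. These conditions do not involve the edges inside $G$, and they force the boundary edges of $G$ to be closed. Lemma~\ref{l:fresh} therefore applies to $\cB=\mathcal V\cap\{G_{i+1}=G\}$ and $f=Z(\cdot,G)$. Summing over $G$ and using \eqref{e:Z}, we get
\[
 \sum_G\nu(G_{i+1}=G)\,\mu_{\beta_1}\big(Z(\cdot,G)\big)\ge\lambda t/2 .
\]
Define $Z_0$ as $Z$, with open paths in place of paths of cost at most $2j$. From now on, let $G$ have the law of $G_{i+1}$ under $\nu$, let $\omega\sim\mu_{\beta_2}$ be \emph{independent} of $G$, and write $\mathbf E$ for the joint expectation. A sprinkling opens a given path of cost at most $2j$ with probability at least $\eps^{2j}$. Lemma~\ref{l:sprinkle}(i) thus gives
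\begin{equation}\label{e:Z0}
 \mathbf E\,Z_0(\omega,G)\ge\eps^{2j}\lambda t/2 .
\end{equation}

\emph{Step 4: averaging over the domain.} Write $x\equiv y$ if $x$ and $y$ are connected inside $B_N$ by $\omega\setminus F$ for every set $F$ of at most $L$ edges with no endpoint in $W_{i+1}$. This is an equivalence relation that depends on $\omega$ alone. Let $r$ be the number of its classes in $\cT$.

There is a set $F(\omega)$ of at most $Lt$ edges, with no endpoint in $W_{i+1}$, whose closing disconnects all inequivalent points of $\cT$ inside $B_N$. Indeed, as long as two inequivalent points are still connected, we close at most $L$ further edges to separate them. Each time, the number of clusters meeting $\cT$ increases.

The open edges inside $G$ partition $\cT$ into $t-Z_0(\omega,G)$ connected classes. Closing the edges of $F(\omega)$ that are inside $G$ leaves at least $r$ classes, and closing one edge creates at most one class. Therefore
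\[
 Z_0(\omega,G)\le t-r+\#\{e\in F(\omega):e\text{ is inside }G\}.
\]
A point outside $W_{i+1}$ belongs to $G$ with probability less than $\lambda_{i+1}$. Since $G$ is independent of $F(\omega)$, the last term has mean at most $Lt\lambda_{i+1}=\eps^{2j}\lambda t/4$. By \eqref{e:Z0}, $\mathbf E(t-r)\ge\eps^{2j}\lambda t/4$. As $t-r$ is at most the number of equivalent pairs, some distinct $x,y\in\cT$ satisfy
\begin{equation}\label{e:pair}
 \mu_{\beta_2}(x\equiv y)\ge\delta:=\frac{\eps^{2j}\lambda}{4t}.
\end{equation}

\emph{Step 5: conclusion.} Join two points of $W$ when they satisfy \eqref{e:pair}. This graph has no independent set of size $t$. A maximal independent set is dominating, so some $w\in W$ has a closed neighborhood $W'$ with $|W'|\ge|W|/t$. The sets $A=W'-w$ and $U=W_{i+1}-w$ have the required properties for large $m$.
\end{proof}

\subsection{Chains of robust connections}

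Say that a connected open subgraph \emph{occupies} $x$ if it contains at least $\frac34\theta|B_{s^2}|$ points of $B_{s^2+s}(x)$. For $a\in A$, let
\[
 \mathcal E_a=\big(\mathcal R(U,a)\cap\mathcal C_{s^2}\cap\tau_a\mathcal C_{s^2}\big)^{(s)},\qquad U_a=(U+B_s)\cup B_{2\ell}\cup B_{2\ell}(a).
\]
By the FKG inequality and Lemmas~\ref{l:giant} and~\ref{l:robust}, the event in parentheses has $\mu_{\beta_2}$-probability at least $c\delta\ge s^{-\alpha}$. Lemma~\ref{l:sharp} gives
\begin{equation}\label{e:step}
 \mu_{\beta_3}(\mathcal E_a)\ge1-s^{-\alpha}.
\end{equation}
If $\omega\in\mathcal E_a$ and $F$ is a set of at most $L$ edges with no endpoint in $U_a$, then some connected subgraph of $\omega\setminus F$ inside $B_{3N}$ occupies both $0$ and $a$.

A \emph{step} is a pair $(g,a)$, where $g$ is an isometry of $\Z^d$ and $a\in A$. It joins $g(0)$ and $g(a)$, it is \emph{good} if the image of $\mathcal E_a$ by $g$ occurs, and its \emph{fragile set} is $g(U_a)$.

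Let $R=\max_{a\in A}\|a\|_\infty$, so that $s<2R\le4N$. After applying a symmetry to $A$ and $U$, we may assume that some $a^*\in A$ has first coordinate $R$. View $\Z^2$ as the span of $\mathbf e_1,\mathbf e_2$. The sets $A+4Rz$, for $z\in\Z^2$, are at mutual distance at least $2R$, so their union $\mathbb A$ is $s$-separated. Put
\[
 P_k=A+4R\big(\{kM+1,\dots,(k+1)M\}\times\{1,\dots,M\}\big).
\]
For $x,y\in B_{N^2}$, write $x\approx y$ if some connected open subgraph inside $B_{N^2}$ occupies both points. Let $\mathcal G$ be the increasing event that at least $3/4$ of the pairs $(x,y)\in P_0\times P_1$ are joined by a sequence $x\approx x_1\approx\dots\approx y$.

\begin{lemma}\label{l:chains}
We have $\mu_{\beta_4}(\mathcal G^c)\le e^{-cL}$.
\end{lemma}

\begin{proof}
The step from $p$ to $p+a^*$, followed by its mirror image, joins $p$ to $p+2R\mathbf e_1$. So $p$ is joined to each of $p\pm4R\mathbf e_1$ and $p\pm4R\mathbf e_2$ by four steps. The fragile sets of these steps lie in $p+V$, where $V\supset U_{a^*}$ is a fixed union of boundedly many isometric copies of $U_{a^*}$. Since $|B_{2\ell}|\le|A|$, the set $V$ is covered by $Cm^{2\eta}|A|$ boxes of radius $s$. As $\mathbb A$ is $s$-separated, every vertex $v$ satisfies
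\begin{equation}\label{e:cong}
 \#\{p\in\mathbb A:v\in p+V\}\le Cm^{2\eta}|A| .
\end{equation}

To $x=a+4Rz\in P_0$ and $y=a'+4Rz'\in P_1$ we attach a chain of at most $CM$ steps. It first goes from $x$ to $a+4Rz'$ through the points $a+4Rz''$, where $z''$ moves from $z$ to $z'$ horizontally and then vertically. It continues with the step of displacement $a'$ from $a+4Rz'$ to $a+y$. It ends with the step of displacement $a$ from $y$ to $a+y$, traversed backwards. Let $\Pi\subset\mathbb A$ consist of $y$ and the points $a+4Rz''$. The fragile sets of the chain lie in $(\Pi+V)\cup B_{2\ell}(a+y)$. The connections provided by good steps lie in $B_{CNM}\subset B_{N^2}$.

Choose $(x,y)$ uniformly. A given point of $\mathbb A$ belongs to $\Pi$ with probability at most $3/(M|A|)$. A given vertex belongs to $B_{2\ell}(a+y)$ with probability at most $|B_{2\ell}|/|P_1|\le1/M$. By \eqref{e:cong}, a given vertex is fragile for a proportion at most $Cm^{2\eta}/M\le Cm^{-\eta}$ of the chains. Hence \emph{any} set of at most $L$ edges touches the fragile sets of at most $1/8$ of the chains.

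By \eqref{e:step}, the expected proportion of chains containing a step that is not good is at most $CMs^{-\alpha}$, which tends to $0$. With $\mu_{\beta_3}$-probability at least $1/2$, this proportion is at most $1/8$. In that case $\omega\setminus F\in\mathcal G$ whenever $|F|\le L$. So $\mu_{\beta_3}(X_{\mathcal G})\ge L/2$, and \eqref{e:hamming} ends the proof.
\end{proof}

\subsection{Proof of Proposition~\ref{p:long}}

Fix $r$, independent of $m$, with $\mu_{\beta_5}(0\lr\Sigma_r)\le1.2\,\theta$. If two distinct clusters of $\omega$ occupy $x$, then at least $1.4\,\theta|B_{s^2+s}|$ points $y\in B_{s^2+s}(x)$ satisfy $y\lr\Sigma_r(y)$. The number of such points, divided by $|B_r|$, is regular. By Lemma~\ref{l:conc}, this event has $\mu_{\beta_4}$-probability at most $e^{-cs}$.

Together with Lemma~\ref{l:chains}, this shows that the following two properties hold outside an event of $\mu_{\beta_4}$-probability at most $N^{C}(e^{-cL}+e^{-cs})$, where $C$ depends on $K$. No point of $B_{N^{2K+3}}$ is occupied by two clusters. The translates of $\mathcal G$ by $4RMk\mathbf e_1$ occur for all $0\le k\le N^{2K}$.

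Assume both properties. For a cluster $\mathcal C$, let $p_{\mathcal C}$ and $p'_{\mathcal C}$ be the proportions of $P_k$ and $P_{k+1}$ that it occupies. Each of these two families has sum at most $1$, and $\sum_{\mathcal C}p_{\mathcal C}p'_{\mathcal C}\ge3/4$. So some $\mathcal C$ has $p_{\mathcal C}\ge3/4$. For this cluster, $3/4\le p_{\mathcal C}p'_{\mathcal C}+(1-p_{\mathcal C})(1-p'_{\mathcal C})$ forces $p'_{\mathcal C}>1/2$. It follows that a single cluster occupies more than half of each $P_k$, for $0\le k\le N^{2K}$. This cluster joins $B_{N^2}$ to $\Sigma_{N^{2K}}$.

Since $L\ge\log^3m$ and $\beta>\beta_4$, we conclude that for large $m$,
\[
 \mu_\beta(B_{N^2}\nleftrightarrow\Sigma_{N^{2K}})\le N^{C}(e^{-cL}+e^{-cs})\le\exp(-\log^2(N^2)).
\]
Thus for every large $m$, \eqref{e:long} holds either at $m$ or at $m^{2K}$. \qed

\section{Uniqueness of large clusters}\label{s:unique}

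We now merge the long paths by sprinkling, following the principle of~\cite{BT} as used in~\cite{CMT,Se}. Let $\mathcal U$ be the following event on pairs $(\omega,\gamma)$: the configuration $\omega$ connects $B_{N/8}$ to $\Sigma_{2N}$, and all the points of $B_{N/4}$ that $\omega$ connects to $\Sigma_N$ are connected to each other by $\omega\cup\gamma$ inside $B_N$.

\begin{proposition}\label{p:unique}
Let $\beta>\beta_c$ and $\eps\in(0,1)$, and let $\gamma$ be an $\eps$-sprinkling. For arbitrarily large $N$ there is an increasing event $\mathcal H$, depending on the edges inside $B_{2N}$, such that with $R=(2N)^{d+1}$:
\begin{enumerate}
\item[(i)] $\mu^f_{R,\beta}(\mathcal H^c)\le R^{-d-1}$;
\item[(ii)] for every $\omega\in\mathcal H$, the probability that $(\omega,\gamma)\notin\mathcal U$ is at most $R^{-d-1}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $\beta_c<\beta_1<\beta_2<\beta$, and define $\mathcal F_n(u)$ by Lemma~\ref{l:fpp}(ii) at $\beta_1$. Let $K$ be a large integer, chosen below independently of $m$. Let $m$ be large and satisfy \eqref{e:long} at $\beta_2$. Put $N=\lfloor m^K/3\rfloor$ and $h=m^2$. The event $\mathcal H$ requires that, for every $x\in B_N$:
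\begin{enumerate}
\item[(a)] $B_m(x)\lr\Sigma_{2N}$;
\item[(b)] for some integer $r\in[h,2h]$, the event $\mathcal F_{2m}(u)$ holds for all $u\in\Sigma_r(x)$.
\end{enumerate}

\emph{Proof of (i).} For a given $x$, (a) fails with $\mu_{\beta_2}$-probability at most $e^{-\log^2m}$. For (b), consider at least $m/10$ radii in $[h,2h]$, spaced by $10m$. The corresponding events depend on disjoint sets of edges. Each fails with $\mu_{\beta_1}$-probability at most $|B_{2h}|(2m)^{-3d}\le1/2$. The number of those that occur is regular, so by Lemma~\ref{l:conc}, (b) fails with $\mu_{\beta_2}$-probability at most $e^{-cm}$. Hence $\mu_{\beta_2}(\mathcal H^c)\le\exp(-\frac12\log^2m)$, and Lemma~\ref{l:bc}(ii) gives (i).

\emph{Proof of (ii).} Fix $\omega\in\mathcal H$ and restrict all configurations to $B_N$. We may assume that $\gamma$ contains independent sprinklings $\gamma_1,\dots,\gamma_{2d}$ of parameter $\eps/(2d)$. Put $\omega_i=\omega\cup\gamma_1\cup\dots\cup\gamma_i$ and $r_i=N/2-iN/(8d)$. Let $\Gamma_i$ be the set of points of $B_{r_i}$ that $\omega$ connects to $\Sigma_N$, and let $n_i\ge1$ be the number of clusters of $\omega_i$ meeting $\Gamma_i$. We claim that, given $\omega_{i-1}$, with probability at least $1-7^de^{-m/4}$,
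\begin{equation}\label{e:rec}
 n_i\le1+n_{i-1}N^{-1/2}.
\end{equation}
Since $n_0\le CN^{d-1}$, iterating \eqref{e:rec} gives $n_{2d}<2$, which proves (ii).

We apply Lemma~\ref{l:merge} with $\xi=\omega_{i-1}$ and $\Gamma=\Gamma_{i-1}$, to the cells $Q_z=B_h(hz)$ such that $Q'_z=B_{3h}(hz)\subset B_{r_{i-1}}$. To check its assumption, suppose that $\xi'\supset\xi$ splits $Q_z$. It then splits the sphere $\Sigma_r(hz)$ given by (b), because every $\omega$-open path from $Q_z$ to $\Sigma_N$ crosses this sphere. The sphere is connected. For adjacent points $u,u'$ on it, $B_{2m}(u)\cap B_{2m}(u')$ meets $\Gamma$ by (a). So $\xi'$ splits one of the boxes $B_{2m}(u)$, and $\mathcal F_{2m}(u)$ provides the required path, with $l=C\log(2m)$.

The $Q'_z$ are disjoint within each class of $z$ modulo $7$. Take $t=m$ in Lemma~\ref{l:merge}. With the stated probability, $\omega_i$ splits at most $n_{i-1}m^{C'}$ cells, where $C'$ does not depend on $K$. There are at least $cN/h$ layers $\{z:\|z\|_\infty=k\}$ with $r_i\le hk\le r_{i-1}-3h$. One of them contains $S\le Cn_{i-1}m^{C'}h/N$ split cells.

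Every cluster counted in $n_i$ contains a point of $\Gamma_{i-1}$ in a cell of this layer. The layer is connected, and by (a) adjacent cells share a point of $\Gamma_{i-1}$. List the cells so that each one after the first is adjacent to an earlier one. After the first, a cell that is not split brings no new cluster, and a split cell brings at most $|B_h|$. Hence $n_i\le1+|B_h|S$. This gives \eqref{e:rec} as soon as $K>2(C'+2d+2)$.
\end{proof}

\section{Renormalization and applications}\label{s:renorm}

\subsection{A Peierls estimate}

We use the following standard fact. Let the sites of a planar $a\times b$ rectangle, with $b\le a\le e^b$, be randomly good or bad. Assume that any $k$ given sites are all bad with probability at most $\delta^k$. Then two given sites are joined by a path of good sites with a probability that tends to $1$ as $\delta\to0$, uniformly in the rectangle and the sites.

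Indeed, if they are not joined, there is a $*$-connected set of $k\ge1$ bad sites that either lies within distance $k$ of one of the two sites or has $k\ge b$. There are at most $C^k$ such sets. In the same way, good sites percolate in $\Z^2$ when $\delta$ is small.

\subsection{Proof of Theorem~\ref{t:main}}

The implication (\textbf{SP})$\Rightarrow$(\textbf{CG}) is \cite[Theorem 2.1]{W1}. We prove the other two.

\medskip\noindent
\emph{$\beta>\beta_c$ implies \textup{(\textbf{SP})}.} Fix $\beta'\in(\beta_c,\beta)$ and take $\eps$ from Lemma~\ref{l:sprinkle} for $(\beta',\beta)$. Take $N$, $R$ and $\mathcal H$ from Proposition~\ref{p:unique} at $\beta'$. In a slab $S$, let $\omega$ have the free averaged law at $\beta'$, and let $\gamma$ be an $\eps$-sprinkling. Call a site $z$ with $B_{2R}(Rz)\subset S$ \emph{good} if $\tau_v\mathcal U$ occurs for all $v\in B_R(Rz)$.

If $v$ and $v'$ are neighbors, a path from $B_{N/8}(v)$ to $\Sigma_{2N}(v)$ starts in $B_{N/4}(v')$ and meets $\Sigma_N(v')$. So a path of good sites from $z$ to $z'$ yields a connection from $B_R(Rz)$ to $B_R(Rz')$ in $\omega\cup\gamma$.

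Let $\mathcal H_z=\bigcap_{v\in B_R(Rz)}\tau_v\mathcal H$. Consider $k$ sites at mutual distance at least $5$, so that their boxes $B_{2R}(Rz)$ are disjoint. Given $\omega$, they are all bad with probability at most
\[
 \prod_z\big(\mathbf 1_{\mathcal H_z^c}+|B_R|R^{-d-1}\big).
\]
This is a decreasing function of $\omega$. Comparison with the product of the free averaged measures bounds its mean by $(2|B_R|R^{-d-1})^k$. Any set of sites has a proportion at least $5^{-d}$ at mutual distance at least $5$. The Peierls estimate therefore applies with $\delta=(C/R)^{5^{-d}}$, and we fix $R$ large.

Let $d\ge3$ and $S=S_{n,6R}$ with $n\ge6R$. Consider the sites with $z_d=3$ and $3\le z_i\le n/R-3$ for $i<d$. We pass from one such site to another by changing one coordinate at a time, each time within a planar square section. So any two of them are joined by good sites with probability at least $1/2$. By Lemma~\ref{l:sprinkle}(i), at inverse temperature $\beta$,
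\[
 \E\Phi^{J,f}_S\big(B_R(Rz)\lr B_R(Rz')\big)\ge1/2 .
\]
Any point of $S\cup\partial S$ can be connected to all the points of one of these boxes by opening $CR^d$ prescribed edges. The FKG inequality gives $\E\Phi^{J,f}_S(x\lr y)\ge c(R)>0$ for all $x,y\in S\cup\partial S$. The finitely many values $n<6R$ are handled by opening all the edges. This is (\textbf{SP}).

Let $d=2$ and $H(n)=\lceil\sqrt n\rceil$. The same argument shows that the vertical faces of a slab of length $n$ and height $\lfloor n^{1/4}\rfloor$ are connected with probability at least $c(R)$, for large $n$. The slab $S_{n,H(n)}$ contains $\lfloor n^{1/4}\rfloor$ edge-disjoint slabs of this kind. By comparison with the product measure, its crossing probability tends to $1$.

\medskip\noindent
\emph{\textup{(\textbf{CG})} implies $\beta>\beta_c$.} Take $N$ large and even. Call $z\in\Z^2$ good if the block $\Lambda_N+Nz/2$ has a crossing cluster and no other cluster of diameter at least $N/4$. The crossing clusters of neighboring good blocks intersect, since each contains a path of diameter at least $N/4$ in the overlap.

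By (\textbf{CG}), the quantity $\zeta=\E\sup_\pi\Phi^{J,\pi}_{\Lambda_N}(0\text{ is bad})$ is as small as we wish. For fixed $N$ it is continuous in the inverse temperature, because only finitely many boundary conditions give distinct measures. So it is still small at some $\beta'<\beta$. By the quenched DLR equation and the independence of the couplings, $k$ edge-disjoint blocks are all bad with $\mu_{\beta'}$-probability at most $\zeta^k$. Good sites therefore percolate. Hence $\theta(\beta')>0$ and $\beta>\beta'\ge\beta_c$. \qed

\subsection{Density estimates and the Ising model}\label{s:appl}

Every result proved under (\textbf{SP}) now holds for $\beta>\beta_c$. For instance, let $\theta^f$ be the percolation probability with free boundary condition, as defined in~\cite{W1}. Proposition 2.2 there gives, for all $\beta>\beta_c$ and $\delta>0$,
\[
 \limsup_N\frac1{N^{d-1}}\log\E\sup_\pi\Phi^{J,\pi}_{\Lambda_N}\big(\text{no crossing cluster has density above }\theta^f-\delta\big)<0 .
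\]
For the Ising model with random ferromagnetic couplings, the phase labels of~\cite[Section 5.5]{W1} require (\textbf{SP}) and the equality of the free and wired infinite volume measures. The latter fails for at most countably many $\beta$~\cite[Theorem 2.3]{W1}. The phase labels are therefore available for all but countably many $\beta>\beta_c$. Likewise, the slab threshold may be replaced by $\beta_c$ in~\cite{W2,W3,BGW}, the other assumptions of these papers being unchanged.

\section{Conclusion}

The coarse graining of the FK measure holds exactly on the open interval $(\beta_c,\infty)$, with or without disorder and for every $q\ge1$. In particular there is no intermediate phase in which the model percolates in $\Z^d$ but not in slabs.

Two neighboring questions are not answered here. Our proof increases $\beta$ slightly at several places, so it does not decide whether the free measure can percolate at $\beta_c$ itself. It also does not decide whether the free and wired measures can differ at some $\beta>\beta_c$.

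\begin{thebibliography}{99}

\bibitem{AG} M.~Aizenman and G.~Grimmett. Strict monotonicity for critical points in percolation and ferromagnetic models. \emph{J. Stat. Phys.} 63, 1991.

\bibitem{BD} V.~Beffara and H.~Duminil-Copin. The self-dual point of the two-dimensional random-cluster model is critical for $q\ge1$. \emph{Probab. Theory Related Fields} 153, 2012.

\bibitem{BT} I.~Benjamini and V.~Tassion. Homogenization via sprinkling. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 53, 2017.

\bibitem{Bo} T.~Bodineau. Slab percolation for the Ising model. \emph{Probab. Theory Related Fields} 132, 2005.

\bibitem{BGW} T.~Bodineau, B.~Graham and M.~Wouts. Metastability in the dilute Ising model. arXiv:1109.0449.

\bibitem{BKKKL} J.~Bourgain, J.~Kahn, G.~Kalai, Y.~Katznelson and N.~Linial. The influence of variables in product spaces. \emph{Israel J. Math.} 77, 1992.

\bibitem{Ce} R.~Cerf. A lower bound on the two-arms exponent for critical percolation on the lattice. \emph{Ann. Probab.} 43, 2015.

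\bibitem{CMT} D.~Contreras, S.~Martineau and V.~Tassion. Supercritical percolation on graphs of polynomial growth. arXiv:2107.06326.

\bibitem{DERST} S.~Diskin, P.~Easo, R.~R.~Radhakrishnan, B.~Sudakov and V.~Tassion. Supercritical sharpness of percolation. arXiv:2603.03257.

\bibitem{DKT} H.~Duminil-Copin, G.~Kozma and V.~Tassion. Upper bounds on the percolation correlation length. arXiv:1902.03207.

\bibitem{GG} B.~Graham and G.~Grimmett. Influence and sharp-threshold theorems for monotonic measures. \emph{Ann. Probab.} 34, 2006.

\bibitem{Gr} G.~Grimmett. \emph{The random-cluster model}. Springer, 2006.

\bibitem{Gr2} G.~Grimmett. \emph{Probability on graphs}. Cambridge University Press, 2010.

\bibitem{GM} G.~Grimmett and J.~M.~Marstrand. The supercritical phase of percolation is well behaved. \emph{Proc. Roy. Soc. London Ser. A} 430, 1990.

\bibitem{GP} G.~Grimmett and M.~Piza. Decay of correlations in random-cluster models. \emph{Comm. Math. Phys.} 189, 1997.

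\bibitem{GKPPS} T.~S.~Gunaratnam, D.~Krachun, C.~Panagiotis, R.~Panis and F.~Severo. Supercritical sharpness for the random cluster representation of real-valued spin models. arXiv:2608.18045.

\bibitem{KKT} D.~Karger, P.~Klein and R.~Tarjan. A randomized linear-time algorithm to find minimum spanning trees. \emph{J. ACM} 42, 1995.

\bibitem{Pi} A.~Pisztora. Surface order large deviations for Ising, Potts and percolation models. \emph{Probab. Theory Related Fields} 104, 1996.

\bibitem{Se} F.~Severo. Slab percolation for the Ising model revisited. \emph{Electron. Commun. Probab.} 29, 2024.

\bibitem{W1} M.~Wouts. A coarse graining for the Fortuin--Kasteleyn measure in random media. arXiv:0705.1630 (whose numbering we follow).

\bibitem{W2} M.~Wouts. Surface tension in the dilute Ising model. The Wulff construction. arXiv:0804.2208.

\bibitem{W3} M.~Wouts. Slow dynamics for the dilute Ising model in the phase coexistence region. arXiv:1206.2952.

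\end{thebibliography}

\end{document}
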